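\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\numberwithin{prop}{section}

\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Area}{Area}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\gen}{\mathsf g}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Rigidity at zero on surfaces]{Rigidity at zero for twisted zeta functions and Poincar\'e series on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a closed oriented surface $\Sigma$ with a metric $g$ whose geodesic flow is Anosov. We prove that the twisted Ruelle zeta function vanishes at zero to the topological order $-\chi(\Sigma)\dim\rho$ for every irreducible representation $\rho$ of $\pi_1(\Sigma)$ if and only if $g$ has constant curvature. When the curvature is not constant, these orders of vanishing determine $g$ up to homothety. In all cases, $g$ is determined up to homothety by the set of representations whose twisted Poincar\'e series does not vanish at zero. Near the trivial character, we show that this set is a complex hypersurface and we compute its tangent cone.
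\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the results}
In this article $\Sigma$ is a closed, connected, oriented surface of genus $\gen\geq2$ and Euler characteristic $\chi=2-2\gen$. It carries a smooth \emph{Anosov metric} $g$, meaning that the geodesic flow $\varphi_t$ on $M=S\Sigma$ is Anosov. Negatively curved metrics are examples. We call $g$ and $g'$ \emph{homothetic} if $g'=c^2\Psi^*g$ for a constant $c>0$ and a diffeomorphism $\Psi$ isotopic to the identity.

A representation $\rho\colon\pi_1(\Sigma)\to\mathrm{GL}_r(\CC)$ defines a flat bundle $E_\rho$, with parallel transport $\tau_\rho$. The twisted \emph{Ruelle zeta function} and \emph{Poincar\'e series} are
\[
\zeta_{g,\rho}(s)=\prod_{\gamma}\det\big(1-e^{-s\ell_g(\gamma)}\tau_\rho(\gamma)\big),\qquad
\eta_{g,\rho,x,y}(s)=\sum_{\gamma\colon x\to y}e^{-s\ell_g(\gamma)}\tau_\rho(\gamma).
\]
The product runs over primitive oriented closed geodesics. The sum runs over geodesic arcs from $x$ to $y$, including the constant arc if $x=y$. Both converge for $\Re s\gg1$ and continue meromorphically to $\CC$, see \cite{DZ16,DR24,HLMT}.

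For the trivial representation, their behavior at $s=0$ is topological: $\zeta$ vanishes to order $-\chi$ \cite{DZ17}, and $\eta(0)=1/\chi$ \cite{DR24}. It is again topological for a generic irreducible representation: $\zeta$ vanishes to order $-\chi\dim\rho$ \cite{HT26}, and $\eta(0)=0$ \cite{HLMT}. Our subject is the remaining representations, and how much of the metric they detect.

\subsubsection{The zeta function}
Let $m_g(\rho)\in\ZZ$ be the order of vanishing of $\zeta_{g,\rho}$ at $0$. Frahm and Spilioti \cite{FS23} proved that in constant curvature
\begin{equation}\label{eq:top}
m_g(\rho)=-\chi\dim\rho
\end{equation}
for \emph{every} $\rho$. Our main result is that no other Anosov metric has this property, and that the failure of \eqref{eq:top} is a complete invariant.

\begin{thm}[Order of vanishing]\label{theo:1}
Let $g$ be an Anosov metric on $\Sigma$.
\begin{enumerate}
\item The formula \eqref{eq:top} holds for all irreducible $\rho$ if and only if $g$ has constant curvature. If the curvature is not constant, there is a representation with finite image, every neighborhood of which contains irreducible representations $\rho_+$ and $\rho_-$ with
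\[
m_g(\rho_\pm)=-\chi\dim\rho_\pm\pm1.
\]
\item Suppose that the curvature of $g$ is not constant. An Anosov metric $g'$ satisfies $m_{g'}(\rho)=m_g(\rho)$ for all irreducible $\rho$ if and only if it is homothetic to $g$.
\end{enumerate}
\end{thm}

\subsubsection{The Poincar\'e series}
Let $\mathcal N_g$ be the set of irreducible representations $\rho$, of any rank, such that for some $x,y\in\Sigma$ the series $\eta_{g,\rho,x,y}$ has a pole or a nonzero value at $s=0$. By \cite[Theorem 1]{HLMT}, it has complex codimension at least one in each rank. It satisfies a theorem of Torelli type, with no exception for constant curvature.

\begin{thm}[Non-vanishing locus]\label{theo:2}
Two Anosov metrics $g,g'$ on $\Sigma$ satisfy $\mathcal N_g=\mathcal N_{g'}$ if and only if they are homothetic.
\end{thm}

Both theorems use representations of all ranks. Our proof gives no bound on the first rank in which \eqref{eq:top} fails.

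\subsubsection{Characters near the trivial one}
Let $\mu$ be the Liouville measure on $M$, of mass $2\pi\Area(\Sigma)$. For a $1$-form $\theta$ on $\Sigma$, put $\hat\theta(x,v)=\theta_x(v)$. On $H^1(\Sigma,\CC)$ we consider the \emph{variance form} and the intersection form,
\begin{equation}\label{eq:Q}
\begin{split}
Q(\theta,\beta)&=\lim_{s\to0^+}\int_0^\infty e^{-st}\int_M(\hat\theta\circ\varphi_{-t})\,\hat\beta\,d\mu\,dt,\\
\Omega(\theta,\beta)&=\int_\Sigma\theta\wedge\beta.
\end{split}
\end{equation}
The form $Q=Q_g$ is symmetric, and positive definite on real classes (Lemma \ref{lem:Q}). Define an operator $J$ and the \emph{dual form} $Q^\vee$ by
\[
Q(\theta,\beta)=\Omega(\theta,J\beta),\qquad Q^\vee(\theta,\beta)=Q(J^{-1}\theta,J^{-1}\beta)=\Omega(J^{-1}\theta,\beta).
\]
We represent classes by harmonic forms, and write $\rho_\theta$ for the character whose flat bundle is $\Sigma\times\CC$ with the connection $d+\theta$.

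\begin{thm}[Small characters]\label{theo:3}
Let $g$ be an Anosov metric on $\Sigma$. There are holomorphic functions $p,z$ on a neighborhood $U$ of $0$ in $H^1(\Sigma,\CC)$, with
\begin{equation}\label{eq:pz}
p(\theta)=\frac{Q(\theta,\theta)}{2\pi\Area(\Sigma)}+O(|\theta|^3),\qquad z(\theta)=\frac{Q^\vee(\theta,\theta)}{\chi}+O(|\theta|^3),
\end{equation}
such that for $\theta\in U$, $x,y\in\Sigma$ and $s$ near $0$,
\begin{gather}
m_g(\rho_\theta)=-\chi+\mathbf 1_{\{z(\theta)=0\}}-\mathbf 1_{\{p(\theta)=0\}},\label{eq:order}\\
\eta_{g,\rho_\theta,x,y}(s)=\frac{s}{s-z(\theta)}\,F_{x,y}(\theta,s).\label{eq:factor}
\end{gather}
Here $F_{x,y}$ is holomorphic, has no zero, and satisfies $F_{x,y}(0,0)=1/\chi$.
\end{thm}

So for $\theta\in U$ the Poincar\'e series is regular at zero, and its value is nonzero exactly on the hypersurface $\{z=0\}$. In particular, the codimension bound of \cite{HLMT} is attained in rank one on every Anosov surface. The examples of \cite[Theorem 2]{HLMT}, given by holomorphic $1$-forms on a hyperbolic surface, form a $\gen$-dimensional subspace of this $(2\gen-1)$-dimensional hypersurface.

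\subsubsection{Symplectic eigenvalues}
The operator $J$ is skew with respect to $Q$. Its eigenvalues are $\pm i\kappa_1,\dots,\pm i\kappa_\gen$, and the numbers $\kappa_j>0$ are the \emph{symplectic eigenvalues} of $Q$. Since $Q^\vee(\theta,\beta)=-Q(\theta,J^{-2}\beta)$, the two quadratic forms in \eqref{eq:pz} are proportional exactly when all the $\kappa_j$ are equal.

Let $\kappa_-(g)$ and $\kappa_+(g)$ be the infimum and the supremum of the symplectic eigenvalues over all finite connected covers of $(\Sigma,g)$. Let $h(g)$ be the exponential growth rate of the area of balls in the universal cover. It equals the topological entropy of the geodesic flow \cite{FM82}.

\begin{thm}[Entropy and area]\label{theo:4}
Every Anosov metric $g$ on $\Sigma$ satisfies
\[
\kappa_-(g)\leq\frac{2\pi}{h(g)}\qquad\text{and}\qquad\kappa_+(g)\geq\sqrt{\frac{2\pi\Area(\Sigma)}{|\chi|}}.
\]
Consequently, $\kappa_-(g)<\kappa_+(g)$ unless $g$ has constant curvature.
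\end{thm}

Both inequalities are equalities in constant curvature, see Remark \ref{rem:hyp}.

\subsection{Related works}
The order of vanishing of the untwisted zeta function of an Anosov surface was computed by Dyatlov and Zworski \cite{DZ17}. Unitary twists are treated in \cite{DGRS,CP20}, and generic twists by Humbert and Tao \cite{HT26}. The order is known to jump under perturbation for volume-preserving Anosov flows in dimension three \cite{CP20} and for metrics on $3$-manifolds \cite{CDDP}; see also \cite{BL26} for counterexamples to Fried's torsion formula on $3$-manifolds. We know of no earlier example of an Anosov surface and a representation of $\pi_1(\Sigma)$ violating \eqref{eq:top}.

The value at zero of the Poincar\'e series was found by Dang and Rivi\`ere \cite{DR24}. The twisted series was studied by Humbert, Lefeuvre, Mu\~noz-Thon and Tao \cite{HLMT}, whose article is our starting point. From these two papers we take the expression of the series through the resolvent and the use of primitives.

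The variance form is classical in the counting of closed orbits in homology classes \cite{KS90}, and it is the restriction to closed forms of Guillarmou's normal operator \cite{Gu17}, up to a constant. We rely on two known rigidity theorems: the entropy rigidity of Katok \cite{Ka82}, and the marked length spectrum rigidity of Anosov surfaces due to Guillarmou, Lefeuvre and Paternain \cite{GLP25}, which extends work of Otal \cite{Ot90} and Croke \cite{Cr90}.

\subsection{Strategy of the proof}
When the trivial character is perturbed, $2\gen-2$ of the $2\gen$ resonances at zero on $1$-forms stay there for cohomological reasons. One of the other two is the resonance $p(\theta)$ on functions. The last one, $z(\theta)$, is the only one seen by the Poincar\'e series. This gives Theorem \ref{theo:3} in \S\ref{sec:small}. If \eqref{eq:top} holds for all induced characters, then on every finite cover $p$ and $z$ have the same tangent cone, and so $\kappa_-=\kappa_+$.

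To prove Theorem \ref{theo:4} in \S\ref{sec:covers}, we pass from finite covers to the universal cover, in the spirit of L\"uck's approximation theorem \cite{Lu94}. Averaging over unitary characters replaces a uniform mixing estimate. In the limit, $Q$ becomes a Dirichlet form on the circle at infinity whose kernel is the Liouville current. The normalized trace of $J^2$ becomes the self-intersection of that current, which is a multiple of the area \cite{Bo88,Ot90}.

For the entropy bound, we exponentiate the nonnegative Hermitian form $Q+i\kappa_-\Omega$. This device goes back to Schoenberg \cite{Sc38}, and its use here was suggested by the boson--fermion correspondence \cite{PS86}. It turns separated points of a large circle into unit vectors making pairwise obtuse angles, and there cannot be many such vectors.

The same limit shows that the variance forms of the finite covers determine the Liouville current, and hence the metric. Theorems \ref{theo:1} and \ref{theo:2} are deduced in \S\ref{sec:end}.

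\section{Preliminaries}

\subsection{Unit tangent bundle}
Let $\pi\colon M\to\Sigma$ be the projection, $X$ the geodesic vector field, $V$ the generator of the positive rotation of the fibers, and $\alpha$ the contact form. We orient $M$ so that $\alpha\wedge d\alpha=d\mu$. Forms on $\Sigma$ are identified with their pullbacks to $M$.

For a current $u$ of degree one on $M$, let $\pi_*u$ be the distribution on $\Sigma$ obtained by integrating $u$ over the fibers, oriented by $V$. If $f$ is a distribution on $M$, and $\beta,\sigma$ are smooth forms on $\Sigma$ of degrees $1$ and $2$, then
\begin{equation}\label{eq:push}
\pi_*(df)=\pi_*(f\alpha)=\pi_*(f\beta)=0,\qquad\int_Mu\wedge\sigma=-\int_\Sigma(\pi_*u)\,\sigma.
\end{equation}
For a closed $1$-form $\theta$ on $\Sigma$, put $d_\theta=d+\theta\wedge$, with cohomology groups $H^k_\theta$. If $\rho_\theta$ is not trivial, then $H^0_\theta(\Sigma)=H^2_\theta(\Sigma)=0$ and $\dim H^1_\theta(\Sigma)=2\gen-2$.

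\begin{lem}\label{lem:gysin}
The pullback $H^1_\theta(\Sigma)\to H^1_\theta(M)$ is an isomorphism, and $\pi_*$ vanishes on $d_\theta$-closed currents of degree one. Every smooth $2$-form $\sigma$ on $\Sigma$ is $d$-exact on $M$, and every current $w$ with $dw=\sigma$ satisfies $\pi_*w=-\chi^{-1}\int_\Sigma\sigma$.
\end{lem}

\begin{proof}
The isomorphism follows from the Gysin sequence and $\chi\neq0$. So a $d_\theta$-closed current of degree one has the form $\beta+d_\theta f$, and \eqref{eq:push} applies. The Levi-Civita connection form $\psi$ satisfies $\psi(V)=1$ and $d\psi=-K_g\,dA_g$, where $K_g$ is the curvature. By Gauss--Bonnet, $\sigma=cK_g\,dA_g+d\beta$ with $c=(2\pi\chi)^{-1}\int_\Sigma\sigma$. The primitive $w=-c\psi+\beta$ has the required fiber integral, and any other primitive differs from it by a closed current.
\end{proof}

\subsection{Twisted Pollicott--Ruelle resonances}\label{sec:res}
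Let $E_u^*$ and $E_s^*$ be the annihilators of the weak unstable and weak stable bundles. On forms on $M$, consider
\[
\LL_\theta=d_\theta\iota_X+\iota_Xd_\theta=\LL_X+\hat\theta,\qquad R_\theta(s)=(\LL_\theta+s)^{-1}=\int_0^\infty e^{-t(\LL_\theta+s)}dt,
\]
where $\Re s\gg1$. We use the following known facts.

\smallskip
(R1) \cite{FS11,DZ16}. The resolvent continues meromorphically to $\CC$; its poles are the \emph{resonances}. For $\theta$ in a bounded set and $\Re s>-1$, it is the inverse of a holomorphic Fredholm family on a fixed anisotropic Sobolev space $\HH$, on which multiplication by smooth functions is bounded. Microlocally, $\HH$ is $H^{-N}$ near $E_u^*$ and $H^N$ near $E_s^*$, with $N$ as large as we wish. Away from resonances, $R_\theta(s)$ inverts $\LL_\theta+s$ on currents with wavefront set in $E_u^*$. On these currents it commutes with $d_\theta$, $\iota_X$, $\alpha\wedge$ and $d\alpha\wedge$.

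\smallskip
(R2) \cite{DZ16}, \cite[(1.2)]{HT26}. Let $m_k$ be the algebraic multiplicity of the resonance $0$ on $k$-forms in $\ker\iota_X$. Then $m_2=m_0$ and $m_g(\rho_\theta)=m_1-2m_0$.

\smallskip
(R3) \cite[Proposition 3.1]{DZ17}. For $\theta=0$ one has $m_0=1$ and $m_1=2\gen$. On functions, the residue of $R_0(s)$ at $0$ is the mean value with respect to $\mu$.

\smallskip
(R4) \cite[Proposition 4.6]{HT26}. If $\rho_\theta$ is unitary and not trivial, then $m_0=0$.

\smallskip
For unitary $\rho_\theta$, there is also no resonance on functions in $\Re s>0$, since the flow acts unitarily on $L^2$.

\section{Characters near the trivial one}\label{sec:small}

In this section we prove Theorem \ref{theo:3}.

\subsection{Resonances near zero}
Fix $\eps\in(0,1)$ such that $0$ is the only resonance of $\LL_0$ in $|s|\leq\eps$. For $\theta$ in a small ball $U$, there is no resonance on the circle $|s|=\eps$, and the operators
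\[
\Pi_\theta=\frac1{2\pi i}\oint_{|s|=\eps}R_\theta(s)\,ds,\qquad G_\theta=\frac1{2\pi i}\oint_{|s|=\eps}R_\theta(s)\,\frac{ds}s
\]
on $\HH$ are holomorphic in $\theta$. Let $C^k_\theta$ be the range of the projector $\Pi_\theta$ on $k$-forms, and let $W_\theta=C^1_\theta\cap\ker\iota_X$. By (R3), $\dim C^0_\theta=1$ and $\dim W_\theta=2\gen$. Moreover
\[
C^1_\theta=W_\theta\oplus C^0_\theta\,\alpha,\qquad C^2_\theta=(\alpha\wedge W_\theta)\oplus C^0_\theta\,d\alpha.
\]
Since $1-\Pi_\theta=\LL_\theta G_\theta$, a smooth $d_\theta$-closed form $w$ satisfies
\begin{equation}\label{eq:homotopy}
w=\Pi_\theta w+d_\theta\iota_XG_\theta w.
\end{equation}
On the other hand, an exact element of $C^k_\theta$ has a primitive with wavefront set in $E_u^*$, by Hodge theory. Applying $\Pi_\theta$ gives a primitive in $C_\theta^{k-1}$. Hence the complex $(C^\bullet_\theta,d_\theta)$ computes $H^\bullet_\theta(M)$, as in \cite{DR20}.

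Define holomorphic functions on $U$, both vanishing at $0$, by
\[
p(\theta)=-\tr\big(\LL_\theta|_{C^0_\theta}\big),\qquad z(\theta)=-\tr\big(\LL_\theta|_{W_\theta}\big)-p(\theta).
\]

\begin{lem}\label{lem:cluster}
For $\theta\in U\setminus\{0\}$,
\[
\det\big((\LL_\theta+s)|_{W_\theta}\big)=s^{2\gen-2}(s-p(\theta))(s-z(\theta)),
\]
and $\pi_*\LL_\theta=-z(\theta)\pi_*$ on $C^1_\theta$.
\end{lem}

\begin{proof}
Let $Z\subset C^1_\theta$ be the subspace of $d_\theta$-closed elements. The map $d_\theta$ is injective on $C^0_\theta$, and $Z/d_\theta C^0_\theta\simeq H^1_\theta(M)$. So $\dim Z=2\gen-1$. The identity $\alpha\wedge d_\theta(f\alpha)=f\alpha\wedge d\alpha$ shows that $Z\cap C^0_\theta\alpha=0$. Thus $Z\oplus C^0_\theta\alpha$ is an $\LL_\theta$-invariant hyperplane of $C^1_\theta$.

The operator $\LL_\theta$ acts by $-p(\theta)$ on the lines $C^0_\theta\alpha$ and $d_\theta C^0_\theta$. It acts by zero on $Z/d_\theta C^0_\theta$, because $\LL_\theta=d_\theta\iota_X$ on $Z$. Since $W_\theta\simeq C^1_\theta/C^0_\theta\alpha$, comparing traces shows that it acts by $-z(\theta)$ on the quotient of $C^1_\theta$ by the hyperplane. This gives the determinant. Finally, $\pi_*$ vanishes on the hyperplane by \eqref{eq:push} and Lemma \ref{lem:gysin}.
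\end{proof}

Together with (R2) and (R3), this proves \eqref{eq:order}.

\subsection{The variance form}
If $\beta$ is a $1$-form on $\Sigma$, then $\hat\beta$ has mean zero. By (R3), the distribution $f_\beta=\lim_{s\to0}R_0(s)\hat\beta$ exists. It solves $Xf_\beta=\hat\beta$, and $Q(\beta,\beta')=\int_Mf_\beta\hat\beta'\,d\mu$. For closed $\beta$, put $u_\beta=\beta-df_\beta$.

\begin{lem}\label{lem:Q}
The form $Q$ is symmetric, descends to cohomology, and is positive definite on $H^1(\Sigma,\RR)$. The map $\beta\mapsto u_\beta$ is an isomorphism $H^1(\Sigma,\CC)\to W_0$, and the exact elements of $C^2_0$ are the multiples of $d\alpha$. For closed $\beta,\beta'$,
\begin{equation}\label{eq:pairing}
\int_M\alpha\wedge u_\beta\wedge\beta'=-Q(\beta,\beta').
\end{equation}
\end{lem}

\begin{proof}
Symmetry follows from the change of variables $v\mapsto-v$ in \eqref{eq:Q}. If $\beta=df$, then $f_\beta-f$ is constant, so $u_\beta=0$ and $Q(\beta,\cdot)=0$. For real $\beta$ we have $Q(\beta,\beta)\geq0$, because $X$ is skew-adjoint on $L^2(\mu)$.

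The current $u_\beta$ is closed, is annihilated by $\iota_X$, has wavefront set in $E_u^*$, and is cohomologous to $\beta$. So $\beta\mapsto u_\beta$ injects $H^1(\Sigma,\CC)$ into $W_0$, and it is onto by dimension. It follows that $dC^1_0=\CC\,d\alpha$.

We have $\alpha\wedge\beta\wedge\beta'=0$, since all three factors vanish on $V$. By Stokes' formula,
\[
\int_M\alpha\wedge df_\beta\wedge\beta'=\int_Mf_\beta\,d\alpha\wedge\beta'=\int_Mf_\beta\hat\beta'\,d\mu.
\]
This proves \eqref{eq:pairing}. If $Q(\beta,\cdot)=0$, then the closed current $\alpha\wedge u_\beta\in C^2_0$ is exact, by Poincar\'e duality and Lemma \ref{lem:gysin}. It is thus a multiple of $d\alpha$, and contraction with $X$ gives $u_\beta=0$. Hence $Q$ is nondegenerate.
\end{proof}

\subsection{Factorizing the Poincar\'e series}
Write $\eta_{\theta,x,y}=\eta_{g,\rho_\theta,x,y}$. For a smooth $2$-form $\sigma$ on $\Sigma$, let $\eta_\theta(s)\sigma$ be the function $y\mapsto\int_\Sigma\eta_{\theta,x,y}(s)\sigma(x)$. The next lemma is a version with parameters of the construction in \cite{DR24,HLMT}.

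\begin{lem}\label{lem:kernel}
We have $\eta_\theta(s)\sigma=-\pi_*R_\theta(s)\iota_X\sigma$. For $\Re s>-1$ and away from resonances, $\eta_{\theta,x,y}(s)$ is holomorphic in $(\theta,s)$ and jointly continuous in all variables.
\end{lem}

\begin{proof}
An Anosov metric has no conjugate points. So $(t,v)\mapsto\pi\varphi_{-t}(y,v)$ gives polar coordinates centered at $y$ on the universal cover. The frame $(\partial_t,V)$ is positive, and $X$ corresponds to $-\partial_t$. Integrating in these coordinates proves the identity for $\Re s\gg1$.

Take $\varrho\in C_c^\infty((T,T+1))$ of integral one and put $\Phi=\int\varrho(t)e^{-t(\LL_\theta+s)}dt$. Then
\[
R_\theta(s)=\Phi R_\theta(s)\Phi+\int_0^\infty k(t)e^{-t(\LL_\theta+s)}dt,\qquad k(t)=1-\int_0^t\varrho*\varrho.
\]
As $k$ vanishes for large $t$, the last term contributes to $\eta_{\theta,x,y}(s)$ a finite sum, which is continuous in all variables and entire in $(\theta,s)$.

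Up to sign, the first term contributes $\langle R_\theta(s)\Phi\iota_X[S_x\Sigma],\Phi^\top[S_y\Sigma]\rangle$, where brackets denote integration currents. The current $\Phi\iota_X[S_x\Sigma]$ has a smooth density on the immersed surface $\bigcup_{T<t<T+1}\varphi_t(S_x\Sigma)$. Since $V$ is transverse to the weak stable bundle, the conormal bundle of this surface tends uniformly to $E_u^*$ as $T\to\infty$. For large $T$ the current therefore belongs to $\HH$, continuously in $x$ and holomorphically in $(\theta,s)$. In the same way, $\Phi^\top[S_y\Sigma]$ belongs to the dual of $\HH$. We conclude by (R1).
\end{proof}

\begin{proof}[Proof of \eqref{eq:factor}]
Suppose that $\sigma=d_\theta w$ for a smooth $1$-form $w$ on $M$. Then $\iota_X\sigma=\LL_\theta w-d_\theta\iota_Xw$. Since $R_\theta(s)$ commutes with $d_\theta$, \eqref{eq:push} gives
\begin{equation}\label{eq:primitive}
\eta_\theta(s)\sigma=-\pi_*w+s\,\pi_*R_\theta(s)w.
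\end{equation}

If $\theta=0$, take $w$ from Lemma \ref{lem:gysin}. As $\pi_*$ vanishes on $C^1_0$, the term $\pi_*R_0(s)w$ is holomorphic in $|s|\leq\eps$. So $\eta_0(s)\sigma$ is holomorphic there, and $\eta_0(0)\sigma=\chi^{-1}\int_\Sigma\sigma$.

If $\theta\neq0$, then $H^2_\theta(\Sigma)=0$. We may take $w$ to be a form on $\Sigma$, so that $\pi_*w=0$. By Lemma \ref{lem:cluster}, the polar part of $\pi_*R_\theta(s)w$ in $|s|\leq\eps$ is
\[
\pi_*(\LL_\theta+s)^{-1}\Pi_\theta w=\frac{\pi_*\Pi_\theta w}{s-z(\theta)}.
\]

In both cases, $s^{-1}(s-z(\theta))\eta_\theta(s)\sigma$ is holomorphic in $|s|\leq\eps$. Define
\[
F_{x,y}(\theta,s)=\frac1{2\pi i}\oint_{|s'|=\eps}\frac{s'-z(\theta)}{s'}\,\frac{\eta_{\theta,x,y}(s')}{s'-s}\,ds',\qquad|s|<\eps.
\]
By Lemma \ref{lem:kernel}, this function is jointly continuous and holomorphic in $(\theta,s)$. By Cauchy's formula, \eqref{eq:factor} and $F_{x,y}(0,0)=1/\chi$ hold as identities between distributions in $(x,y)$. They hold pointwise by continuity. As $\Sigma$ is compact, no $F_{x,y}$ vanishes on a small enough neighborhood of $(0,0)$.
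\end{proof}

\subsection{Second order expansions}
It remains to prove \eqref{eq:pz}. We fix $\theta$ and expand along the line $t\mapsto t\theta$.

\subsubsection{The function $p$}
Write $f(t)=\Pi_{t\theta}1=1+tf_1+O(t^2)$. Integrating the equation $(X+t\hat\theta+p(t\theta))f(t)=0$ gives
\[
p(t\theta)\int_Mf(t)\,d\mu=-t^2\int_M\hat\theta f_1\,d\mu+O(t^3).
\]
So $p(t\theta)=O(t^2)$, and the equation at first order is $Xf_1=-\hat\theta$. By (R3), $f_1+f_\theta$ is constant. This yields the expansion of $p$.

\subsubsection{The function $z$}
Fix $\sigma$ with $\int_\Sigma\sigma=1$, and a smooth form $w$ on $M$ with $dw=\sigma$. Put
\[
u(t)=\Pi_{t\theta}\iota_X\sigma=u_0+tu_1+t^2u_2+O(t^3)\in W_{t\theta}.
\]
Integrating $\eta_{t\theta}(s)\sigma$ over the circle $|s|=\eps$, and using Lemma \ref{lem:kernel} and \eqref{eq:factor}, we obtain
\begin{equation}\label{eq:residue}
-\pi_*u(t)=z(t\theta)\big(\chi^{-1}+O(t)\big).
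\end{equation}

We first compute $u_0$ and $u_1$. We have $\sigma=\alpha\wedge\iota_X\sigma$ and $d_{t\theta}\sigma=0$. So \eqref{eq:homotopy} gives
\[
\alpha\wedge u(t)=d_{t\theta}y(t)-t\theta\wedge w,\qquad y(t)=w-\iota_XG_{t\theta}\sigma.
\]
At $t=0$, this says that $\alpha\wedge u_0$ is exact. By Lemma \ref{lem:Q}, $u_0=0$ and $y(0)$ is closed. From $u(t)=\Pi_{t\theta}u(t)$ we then get $u_1\in W_0$, say $u_1=u_\beta$. At first order,
\[
\alpha\wedge u_\beta=dy'(0)+(w-y(0))\wedge\theta.
\]
We wedge with a closed form $\beta'$ on $\Sigma$ and integrate. By \eqref{eq:pairing}, \eqref{eq:push} and Lemma \ref{lem:gysin}, we find $-Q(\beta,\beta')=\chi^{-1}\Omega(\theta,\beta')$. This means that $\beta=\chi^{-1}J^{-1}\theta$.

Next, the current $d_{t\theta}u(t)=t^2(du_2+\theta\wedge u_\beta)+O(t^3)$ lies in $C^2_{t\theta}$. Its leading coefficient
\[
du_2+\theta\wedge u_\beta=du_2+\theta\wedge\beta+d(f_\beta\theta)
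\]
therefore lies in $C^2_0$. It is exact by Lemma \ref{lem:gysin}, so it equals $c\,d\alpha$ for some $c\in\CC$. Hence $c\alpha-u_2-f_\beta\theta$ is a primitive of $\theta\wedge\beta$, and Lemma \ref{lem:gysin} gives
\[
\pi_*u_2=\chi^{-1}\Omega(\theta,\beta)=-\chi^{-2}Q^\vee(\theta,\theta).
\]
Since $\pi_*u_1=0$, \eqref{eq:residue} yields the expansion of $z$. Theorem \ref{theo:3} is proved.\qed

\begin{rem}\label{rem:hyp}
In curvature $-1$, the mean value property shows that the autocorrelation of $\hat\theta$ is $\pi\|\theta\|_{L^2}^2\cosh^{-2}(t/2)$ for a real harmonic form $\theta$. Hence $J=2\pi\star$, and all symplectic eigenvalues equal $2\pi$. Then \eqref{eq:pz} gives $z=-p+O(|\theta|^3)$, as predicted by the functional equation of the Selberg zeta function.
\end{rem}

\section{The variance form on finite covers}\label{sec:covers}

In this section we prove Theorem \ref{theo:4}. If $q\colon\Sigma'\to\Sigma$ is a finite cover, then $Q(q^*\theta,\beta)=Q(\theta,q_*\beta)$, and likewise for $\Omega$. So $q^*$ multiplies $Q$ and $\Omega$ by the degree and commutes with $J$. In particular, the symplectic eigenvalues of a surface reappear in all its finite covers. Passing to a cover changes neither $\kappa_\pm$, nor $h$, nor $\Area(\Sigma)/|\chi|$. We may therefore assume in this section that $\gen\geq3$.

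\subsection{The Liouville current}
Fix an auxiliary hyperbolic metric $g_0$ and write $\Sigma=\Gamma\backslash\DD$, where $\DD$ is the Poincar\'e disc, with center $o$ and distance $d_0$. Let $D$ be a bounded fundamental domain. From now on, the Hodge star, the Hodge Laplacian $\Delta$, harmonic forms, norms of forms and integrals of kernels all refer to $g_0$.

We recall some standard facts, see \cite{Ot90,GLP25}. The oriented $g$-geodesics $\ell$ in $\DD$ are minimizing. By the Morse lemma, they stay at uniformly bounded distance from $g_0$-geodesics. They are parametrized by their endpoints $\ell_-\neq\ell_+$ in $\mathbb S^1$. Two of them cross if and only if their endpoints are linked, and then they cross once.

The \emph{Liouville current} $L=L_g$ is the measure on the space of oriented geodesics defined by $d\mu=dL\,dt$. It is invariant under $\Gamma$ and under reversal of orientation, and the geodesics with a given endpoint form a null set. Crofton's formula reads
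\begin{equation}\label{eq:crofton}
L\{\ell:\ell\text{ separates }x\text{ from }y\}=4d_g(x,y).
\end{equation}
Covering a ball by unit balls gives $L\{\ell:d_0(x,\ell)\leq r\}\leq Ce^r$. Therefore
\begin{equation}\label{eq:decay}
\sup_{x\in\DD}\int e^{-2d_0(x,\ell)}\,dL(\ell)<\infty.
\end{equation}
For $\phi,\psi\in C^\infty(\mathbb S^1)$, define
\[
\EE_g(\phi,\psi)=\frac12\int\big(\phi(\ell_+)-\phi(\ell_-)\big)\big(\psi(\ell_+)-\psi(\ell_-)\big)\,dL(\ell),\quad\Omega_\infty(\phi,\psi)=\int_{\mathbb S^1}\phi\,d\psi.
\]
Both forms are continuous in the $C^1$ norm, by \eqref{eq:decay}. The next proposition, proved in \S\ref{sec:limit}, relates them to finite covers.

\begin{prop}\label{prop:limit}
Let $g,g'$ be Anosov metrics and $c,c',\kappa\in\RR$. Suppose that
\[
(cQ_g+c'Q_{g'}+i\kappa\Omega)(\theta,\bar\theta)\geq0
\]
for every class $\theta\in H^1(\Sigma',\CC)$ on every finite cover $\Sigma'$. Then for all $\phi\in C^\infty(\mathbb S^1,\CC)$,
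\[
(c\,\EE_g+c'\EE_{g'}+i\kappa\Omega_\infty)(\phi,\bar\phi)\geq0.
\]
\end{prop}

\subsection{Passing to the universal cover}\label{sec:limit}

\subsubsection{Smoothing}
Choose an even function $\varrho\in C_c^\infty((-1,1))$ with $\varrho\geq0$ and $\int\varrho=1$. Let $S=\int\varrho(t)\cos(t\sqrt\Delta)\,dt$. This self-adjoint operator has a smooth kernel supported in $\{d_0\leq1\}$. It commutes with $d$ and $\star$, and it fixes harmonic forms. It has norm at most one, and $S^j$ converges strongly to the projector onto $L^2$ harmonic forms.

Let $\mathbf 1_\ell$ be the indicator function of the half-plane to the left of $\ell$. Put $f_\ell=S\mathbf 1_\ell$ and $\omega_\ell=-\star df_\ell$. The forms $\omega_\ell$ are uniformly bounded and supported in the $1$-neighborhood of $\ell$. By Stokes' formula, $\langle\theta,\omega_\ell\rangle=\int_\ell S\theta$ for compactly supported $\theta$. Define a $\Gamma$-invariant kernel acting on $1$-forms by
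\[
a(x,y)=\frac12\int\omega_\ell(x)\otimes\omega_\ell(y)\,dL(\ell).
\]
For $s\geq0$, let $a_s$ be the kernel of the sesquilinear form
\[
\frac12\int\!\!\iint e^{-s|t-t'|}\,S\theta(\dot\ell(t))\,\overline{S\theta'(\dot\ell(t'))}\,dt\,dt'\,dL(\ell).
\]
Then $a_0=a$. For $s>0$, reversal of orientation shows that this form equals $\langle(X+s)^{-1}\widehat{S\theta},\widehat{S\theta'}\rangle_{L^2(\mu)}$.

Fix a nonnegative $b\in C_c^\infty(\DD)$ with $b\geq1$ on the $1$-neighborhood of $D$. For $\gamma\in\Gamma$, put
\[
w_s(\gamma)=\int\!\!\iint e^{-s|t-t'|}\,b(\ell(t))\,b(\gamma^{-1}\ell(t'))\,dt\,dt'\,dL(\ell),\qquad w=w_0.
\]
For $x\in D$, $y\in\gamma D$ and $s\geq0$, we have
\begin{equation}\label{eq:domination}
|a_s(x,y)|+\int|\omega_\ell(x)|\,|\omega_\ell(y)|\,dL(\ell)\leq Cw(\gamma).
\end{equation}

\begin{lem}\label{lem:green}
One has $\displaystyle\sum_{\mathfrak h\in H_1(\Sigma,\ZZ)}\Big(\sum_{[\gamma]=\mathfrak h}w(\gamma)\Big)^2<\infty$. In particular $w\in\ell^2(\Gamma)$.
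\end{lem}

\begin{proof}
Let $\xi$ be a unitary character of $\Gamma$. Let $R_\xi(s)$ be the associated resolvent on functions, and $b_\xi$ the $\xi$-equivariant periodization of $b$. For $s>0$, unfolding gives
\[
\sum_\gamma w_s(\gamma)\xi(\gamma)=2\langle R_\xi(s)b_\xi,b_\xi\rangle_{L^2(\mu)}.
\]
We claim that this is $O(\operatorname{dist}(\xi,1)^{-2})$, uniformly in $s\in(0,1]$. Away from the trivial character, this follows from (R1), (R4) and compactness. Near it, write $\xi=\rho_{i\beta}$ with $\beta$ real. The resolvent is then $\Pi_{i\beta}/(s-p(i\beta))$ plus a bounded term. By \eqref{eq:pz} and Lemma \ref{lem:Q}, $|s-p(i\beta)|\geq-\Re p(i\beta)\geq|\beta|^2/C$, which proves the claim.

The torus of unitary characters has dimension $2\gen\geq6$, so $\operatorname{dist}(\xi,1)^{-4}$ is integrable on it. Parseval's identity and monotone convergence as $s\to0$ finish the proof.
\end{proof}

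\subsubsection{Convergence of kernels}
By residual finiteness, there is a decreasing sequence of normal subgroups $\Gamma_n\subset\Gamma$, of finite index $N_n$, with trivial intersection. The injectivity radius of $\Sigma_n=\Gamma_n\backslash\DD$ tends to infinity. Given a unitary character $\xi$ of $\Gamma_n$, we consider operators on $\xi$-twisted $1$-forms on $\Sigma_n$, with the normalized Hilbert--Schmidt norm $\|B\|_n^2=N_n^{-1}\tr(B^*B)$. For $\Gamma$-invariant kernels on $\DD$, put
\[
\|k\|_\Gamma^2=\int_D\int_\DD|k(x,y)|^2\,dy\,dx,\qquad\tr_\Gamma(kk')=\int_D\int_\DD\tr\big(k(x,y)k'(y,x)\big)\,dy\,dx.
\]
Let $k_\xi$ denote the $\xi$-periodization of $k$ over $\Gamma_n$. We call $k$ \emph{local} if it is bounded and vanishes outside some set $\{d_0\leq T\}$. For local kernels and large $n$, we have $\|k_\xi\|_n=\|k\|_\Gamma$ and $N_n^{-1}\tr(k_\xi k'_\xi)=\tr_\Gamma(kk')$.

Let $\xi_n$ be unitary characters of $\Gamma_n$, and $B_n$ operators on $\xi_n$-twisted forms. We write $B_n\to k$ if for every $\delta>0$ there is a local kernel $k'$ such that
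\[
\|k-k'\|_\Gamma<\delta\qquad\text{and}\qquad\limsup_n\|B_n-k'_{\xi_n}\|_n<\delta.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:traces}
B_n\to k,\quad B'_n\to k'\quad\Longrightarrow\quad N_n^{-1}\tr(B_nB'_n)\to\tr_\Gamma(kk').
\end{equation}

For $\xi\neq1$ and $s\geq0$, define an operator $A_\xi(s)$ on $\xi$-twisted $1$-forms by
\[
\langle A_\xi(s)\theta,\theta'\rangle=\langle R_\xi(s)\widehat{S\theta},\widehat{S\theta'}\rangle_{L^2(\mu)},\qquad A_\xi=A_\xi(0).
\]
By (R1) and (R4) on $\Sigma_n$, it has a smooth kernel depending continuously on $(\xi,s)$. For $s>0$, it equals $(a_s)_\xi$.

Suppose that $\xi\neq1$ has finite order. Then the $\xi$-twisted harmonic forms make up an eigenspace of the deck group in the cohomology of the finite cover $\ker\xi\backslash\DD$. This space is $J$-invariant and has dimension $N_n|\chi|$. On it,
\begin{equation}\label{eq:isotypic}
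Q(\theta,\bar\theta')=\operatorname{ord}(\xi)\,\langle A_\xi\theta,\theta'\rangle,\qquad\Omega(\theta,\bar\theta')=\operatorname{ord}(\xi)\,\langle\star\theta,\theta'\rangle.
\end{equation}

\begin{lem}\label{lem:approx}
There are characters $\xi_n\neq1$ of $\Gamma_n$, of finite order, such that $A_{\xi_n}\to a$. They can be chosen to work for two Anosov metrics at once.
\end{lem}

\begin{proof}
Write $k^T=k\mathbf 1_{\{d_0\leq T\}}$, and take $k=a_s-a_s^T$ with $s>0$. Average over all unitary characters of $\Gamma_n$ with the Haar probability measure. Orthogonality of characters and the inclusion $[\Gamma_n,\Gamma_n]\subset[\Gamma,\Gamma]$ give
\[
\int\|k_\xi\|_n^2\,d\xi\leq\int_D\int_\DD\sum_{\gamma\in[\Gamma,\Gamma]}|k(x,y)|\,|k(x,\gamma y)|\,dy\,dx.
\]
By \eqref{eq:domination} and Lemma \ref{lem:green}, the right side is at most a number $\delta(T)>0$ which is independent of $n$ and $s$, and tends to $0$ as $T\to\infty$. Letting $s\to0$, Fatou's lemma gives
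\[
\int\|A_\xi-a^T_\xi\|_n^2\,d\xi\leq\delta(T).
\]

Choose $T_n\to\infty$ smaller than the injectivity radius of $\Sigma_n$. The integrand is continuous on $\{\xi\neq1\}$, and characters of finite order are dense. So there is such a character $\xi_n\neq1$ with $\|A_{\xi_n}-a^{T_n}_{\xi_n}\|_n^2\leq2\delta(T_n)$. For fixed $T\leq T_n$, we also have
\[
\|(a^{T_n}-a^T)_{\xi_n}\|_n=\|a^{T_n}-a^T\|_\Gamma\leq\|a-a^T\|_\Gamma.
\]
The right side tends to $0$ as $T\to\infty$, because $w\in\ell^2(\Gamma)$. Hence $A_{\xi_n}\to a$. For two metrics, apply the argument to the sum of the two integrands.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:limit}]
Take $\xi_n$ from Lemma \ref{lem:approx}. Let $P_n$ be the orthogonal projector onto $\xi_n$-twisted harmonic $1$-forms, and $P$ the one onto $L^2$ harmonic $1$-forms on $\DD$. We have $\|P_n\|_n^2=|\chi|$. We also have $\|P\|_\Gamma^2=|\chi|$, since the formula for the Bergman kernel gives $\tr P(x,x)=1/2\pi$. So for fixed $j$ and large $n$,
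\begin{equation}\label{eq:luck}
\|S^j-P_n\|_n^2=\|S^j\|_n^2-|\chi|=\|S^j\|_\Gamma^2-|\chi|=\|S^j-P\|_\Gamma^2.
\end{equation}
The right side tends to $0$ as $j\to\infty$, by the spectral theorem and dominated convergence.

By density, we may assume that $\phi$ is a trigonometric polynomial. Let $\theta$ be the differential of its harmonic extension to $\DD$, so that $|\theta(x)|\leq Ce^{-d_0(o,x)}$. We can write $\theta=P\theta_0$ with $\theta_0$ smooth and compactly supported. Indeed, by rotational symmetry, each monomial $1$-form is a nonzero multiple of the projection of its product with a nonnegative radial bump function.

The kernel $e=\sum_{\gamma\in\Gamma}\gamma^*\theta_0\otimes\overline{\gamma^*\theta_0}$ is local. Its periodizations $e_n=e_{\xi_n}$ are nonnegative operators of uniformly bounded norm. Comparing with the local kernels $S^jeS^j$ and using \eqref{eq:luck}, we get
\[
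P_ne_nP_n\to PeP=\sum_{\gamma\in\Gamma}\gamma^*\theta\otimes\overline{\gamma^*\theta}.
\]
Let primes refer to $g'$, and put $B_n=cA_{\xi_n}+c'A'_{\xi_n}+i\kappa\star S$. Then $B_n\to k=ca+c'a'+i\kappa\star S$. The hypothesis and \eqref{eq:isotypic} give $P_nB_nP_n\geq0$, so $\tr(B_nP_ne_nP_n)\geq0$. By \eqref{eq:traces} and unfolding,
\[
0\leq\tr_\Gamma(k\,PeP)=\int_\DD\int_\DD\langle k(x,y)\theta(y),\theta(x)\rangle\,dy\,dx.
\]
Here everything converges absolutely, by \eqref{eq:decay} and the bound $\int_\DD|\theta||\omega_\ell|\leq Ce^{-d_0(o,\ell)}$. Finally, $S\theta=\theta$. So $\langle\theta,\omega_\ell\rangle=\phi(\ell_+)-\phi(\ell_-)$ and $\langle\star S\theta,\theta\rangle=\int_\DD\theta\wedge\bar\theta=\Omega_\infty(\phi,\bar\phi)$. The double integral is therefore $(c\,\EE_g+c'\EE_{g'}+i\kappa\Omega_\infty)(\phi,\bar\phi)$.
\end{proof}

\subsection{The area bound}

\begin{prop}\label{prop:area}
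One has $|\chi|\,\kappa_+(g)^2\geq2\pi\Area_g(\Sigma)$.
\end{prop}

\begin{proof}
Let $A_n=A_{\xi_n}$. For a twisted function $f$ on $\Sigma_n$, we have $\widehat{df}=Xf$, and $f$ is orthogonal in $L^2(\mu)$ to every $\hat\theta$. It follows that $A_n$ annihilates exact forms and takes values in coclosed forms. So $\star A_n$ is block triangular in the Hodge decomposition, and its only nonzero diagonal block is the one on harmonic forms. By \eqref{eq:isotypic}, that block is the restriction of $J$. Therefore
\[
-N_n^{-1}\tr\big((\star A_n)^2\big)\leq|\chi|\,\kappa_+(g)^2.
\]
By \eqref{eq:traces}, the left side converges to
\begin{equation}\label{eq:selfint}
-\tr_\Gamma\big((\star a)^2\big)=\frac14\iint I(\ell,\ell')\Big(\int_Ddf_\ell\wedge df_{\ell'}\Big)\,dL(\ell)\,dL(\ell'),
\end{equation}
where $I(\ell,\ell')=\int_\DD df_\ell\wedge df_{\ell'}$. Fubini's theorem applies by \eqref{eq:domination}, since $w\in\ell^2(\Gamma)$.

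Almost every pair $(\ell,\ell')$ has no common endpoint. The $1$-neighborhoods of $\ell$ and $\ell'$ then have bounded intersection. By Stokes' formula we may replace $f_\ell$ by $\mathbf 1_\ell$ in $I(\ell,\ell')$, which gives $I(\ell,\ell')=-\int_\ell df_{\ell'}$. This is $\pm1$ if the two geodesics cross, and $0$ otherwise.

Split \eqref{eq:selfint} according to the translate $\gamma D$ containing the crossing point, and translate each piece by $\gamma^{-1}$. The inner integrals over the sets $\gamma^{-1}D$ add up to $I(\ell,\ell')$. So \eqref{eq:selfint} equals
\[
\frac14(L\otimes L)\{\ell\text{ and }\ell'\text{ cross in }D\}=\int\operatorname{length}_g(\ell\cap D)\,dL(\ell)=2\pi\Area_g(\Sigma),
\]
by \eqref{eq:crofton} and the definition of $L$.
\end{proof}

\subsection{The entropy bound}

\begin{prop}\label{prop:entropy}
One has $h(g)\,\kappa_-(g)\leq2\pi$.
\end{prop}

\begin{proof}
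Assume that $\kappa=\kappa_-(g)>0$. On every finite cover, diagonalizing $J$ shows that $(Q+i\kappa\Omega)(\theta,\bar\theta)\geq0$. By Proposition \ref{prop:limit}, the Hermitian form defined by $\EE_g+i\kappa\Omega_\infty$ is nonnegative. We abbreviate $\EE(\phi)=\EE_g(\phi,\phi)$.

\emph{Step 1. Exponentiation.} For real functions $\phi_1,\dots,\phi_N$, the matrix with entries $B_{jk}=(\EE_g+i\kappa\Omega_\infty)(\phi_j,\phi_k)$ is positive semidefinite. By the Schur product theorem, so is the matrix with entries $\exp\big(t(B_{jk}-\frac12B_{jj}-\frac12B_{kk})\big)$, for every $t>0$. The sum of its entries is nonnegative, that is,
\begin{equation}\label{eq:schur}
N+\sum_{j\neq k}e^{-\frac t2\EE(\phi_j-\phi_k)}\cos\big(t\kappa\,\Omega_\infty(\phi_j,\phi_k)\big)\geq0.
\end{equation}
Fix $t\in(\pi/\kappa,2\pi/\kappa)$. Then $\cos(t\kappa/2)<0$, so there are small $\delta,c>0$ such that
\begin{equation}\label{eq:cos}
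\cos(t\kappa u)\leq-c\qquad\text{whenever }\tfrac12-3\delta\leq|u|\leq\tfrac12.
\end{equation}

\emph{Step 2. Test functions.} For $x\in\DD$, let $\nu_x$ be the visual probability measure of $g_0$ on $\mathbb S^1$ seen from $x$. Let $\phi_x$ be a smooth real function with $d\phi_x=\nu_x-\nu_o$. Let $I_\ell$ be the arc at infinity to the left of $\ell$. The increment of $\phi_x-\phi_y$ between the endpoints of $\ell$ is $\pm(\nu_x(I_\ell)-\nu_y(I_\ell))$. By the Morse lemma,
\[
|\nu_x(I_\ell)-\mathbf 1_\ell(x)|\leq Ce^{-d_0(x,\ell)}.
\]
The triangle inequality in $L^2(L)$, together with \eqref{eq:crofton} and \eqref{eq:decay}, now gives
\begin{equation}\label{eq:energy}
\EE(\phi_x-\phi_y)^{1/2}\leq\big(2d_g(x,y)\big)^{1/2}+C.
\end{equation}

Let $Y_o,Y_x,Y_y$ be independent points of $\mathbb S^1\simeq[0,2\pi)$ with laws $\nu_o,\nu_x,\nu_y$. Writing $\phi_x$ and $\phi_y$ as differences of distribution functions, we find
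\begin{align*}
\Omega_\infty(\phi_x,\phi_y)&=\mathbb P(Y_o<Y_x)+\mathbb P(Y_x<Y_y)+\mathbb P(Y_y<Y_o)-\tfrac32\\
&=\mathbb P\big((Y_o,Y_x,Y_y)\text{ is in positive cyclic order}\big)-\tfrac12.
\end{align*}
Consequently, if $\nu_o,\nu_x,\nu_y$ give mass at least $1-\delta$ to three pairwise disjoint arcs respectively, then
\begin{equation}\label{eq:half}
\tfrac12-3\delta\leq|\Omega_\infty(\phi_x,\phi_y)|\leq\tfrac12.
\end{equation}

\emph{Step 3. Counting.} For $x\neq o$, let $I_x$ be the arc centered at $x/|x|$ with $\nu_x(I_x)=1-\delta$. For any point of $I_x$, the hyperbolic angle at $x$ between this point and $o$ is at least $\pi\delta$. So $x$ is within a distance depending only on $\delta$ of the hyperbolic ray from $o$ to this point.

Suppose that $d_g(o,x)=d_g(o,y)=R$ and $I_x\cap I_y\neq\emptyset$. By the Morse lemma, $x$ and $y$ are then at bounded distance from a single minimizing $g$-geodesic issued from $o$. Hence $d_g(x,y)<C_1$, where $C_1$ does not depend on $R$.

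Let $\Lambda_R$ be a maximal $C_1$-separated subset of the $g$-circle of center $o$ and radius $R$. The arcs $I_x$, $x\in\Lambda_R$, are pairwise disjoint, and their lengths tend uniformly to $0$ as $R\to\infty$. For large $R$, the pigeonhole principle gives $N\geq\delta|\Lambda_R|/4$ of them inside one arc of $\nu_o$-measure $\delta$. Using the complementary arc for $\nu_o$, we see that \eqref{eq:half} holds for any two of these $N$ points. Their mutual distances are at most $2R$. So \eqref{eq:schur}, \eqref{eq:cos} and \eqref{eq:energy} imply
\[
N\geq c\,N(N-1)\exp\Big(-\frac t2\big(2\sqrt R+C\big)^2\Big).
\]
Hence $|\Lambda_R|\leq e^{2tR+O(\sqrt R)}$. The annulus $\{R\leq d_g(o,\cdot)\leq R+1\}$ is covered by the balls of radius $C_1+1$ centered on $\Lambda_R$, so $h(g)\leq2t$. We conclude by letting $t$ decrease to $\pi/\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:4}]
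The two inequalities are Propositions \ref{prop:entropy} and \ref{prop:area}. Katok's theorem \cite[Theorem B]{Ka82} states that $h(g)^2\Area_g(\Sigma)\geq2\pi|\chi|$, with strict inequality unless the curvature is constant. The strict inequality can be written $2\pi/h(g)<\sqrt{2\pi\Area_g(\Sigma)/|\chi|}$, and it gives $\kappa_-(g)<\kappa_+(g)$.
\end{proof}

\section{Proof of Theorems \ref{theo:1} and \ref{theo:2}}\label{sec:end}

\subsection{The variance forms determine the metric}

\begin{prop}\label{prop:torelli}
Let $g,g'$ be Anosov metrics on $\Sigma$. Suppose that every finite cover of $\Sigma$ has a further finite cover on which $Q_g$ and $Q_{g'}$ are proportional. Then $g$ and $g'$ are homothetic.
\end{prop}

\begin{proof}
Pullback multiplies both forms by the degree. So $Q_{g'}=cQ_g$ on every finite cover, with a single constant $c>0$. Applying Proposition \ref{prop:limit} to $\pm(Q_{g'}-cQ_g)$ gives $\EE_{g'}=c\,\EE_g$. If $\phi$ and $\psi$ have disjoint supports, then
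\[
\EE_g(\phi,\psi)=-\int\phi(\ell_-)\psi(\ell_+)\,dL_g(\ell).
\]
Hence $L_{g'}=cL_g$, as measures on pairs of distinct points of $\mathbb S^1$.

Let $\gamma\in\pi_1(\Sigma)$ be nontrivial, and consider the pairs linked with its two fixed points, modulo $\langle\gamma\rangle$. By \eqref{eq:crofton}, their $L_g$-mass is four times the length of the closed $g$-geodesic in the class of $\gamma$. So $g'$ and $c^2g$ have the same marked length spectrum. By \cite{GLP25}, two Anosov metrics on $\Sigma$ with the same marked length spectrum are isometric by a diffeomorphism isotopic to the identity.
\end{proof}

\subsection{Induced representations}
Let $q\colon\Sigma'\to\Sigma$ be a finite normal cover and $\theta\in H^1(\Sigma',\CC)$. Let $\rho(\theta)$ be the representation of $\pi_1(\Sigma)$ induced from $\rho_\theta$. Its flat bundle is $q_*E_{\rho_\theta}$, and $\rho(0)$ has finite image. Lifting geodesics to $\Sigma'$ shows that
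\[
\zeta_{g,\rho(\theta)}=\zeta_{q^*g,\rho_\theta},\qquad\eta_{g,\rho(\theta),x,y}=\big(\eta_{q^*g,\rho_\theta,x',y'}\big)_{q(x')=x,\ q(y')=y}.
\]
Moreover $\chi(\Sigma')=\chi\dim\rho(\theta)$. So Theorem \ref{theo:3} on $\Sigma'$ describes both functions at zero when $\theta$ is small.

Call a class in $H^1(\Sigma',\CC)$ \emph{free} if it is nonzero and no nontrivial deck transformation fixes it. The fixed space of such a transformation is the cohomology of a surface of smaller genus. So the free classes are the complement of finitely many proper subspaces. If $\theta$ is free and small, then the restriction of $\rho(\theta)$ to $\pi_1(\Sigma')$ is a sum of distinct characters, which $\pi_1(\Sigma)$ permutes transitively. Thus $\rho(\theta)$ is irreducible.

\begin{lem}\label{lem:cones}
Let $f_j=q_j+O(|\theta|^3)$, $j=1,2,3$, be holomorphic functions near $0\in H^1(\Sigma',\CC)$, where the $q_j$ are nondegenerate quadratic forms. Suppose that neither $q_2$ nor $q_3$ is proportional to $q_1$. Then there are free classes $\theta$ arbitrarily close to $0$ with $f_1(\theta)=0$, $f_2(\theta)\neq0$ and $f_3(\theta)\neq0$.
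\end{lem}

\begin{proof}
The dimension is at least $4$, so the quadric $\{q_1=0\}$ is irreducible and lies in no hyperplane. It therefore contains a free class $v$ with $q_2(v)q_3(v)\neq0$. The function $(t,v')\mapsto t^{-2}f_1(tv')$ is holomorphic near $(0,v)$, equals $q_1(v')$ at $t=0$, and $dq_1(v)\neq0$. The implicit function theorem gives $v(t)\to v$ with $f_1(tv(t))=0$. Take $\theta=tv(t)$ with $t\neq0$ small.
\end{proof}

When the lemma is applied to a pair of functions, it is understood that $f_3=f_2$.

\subsection{End of the proofs}
A homothety rescales $s$ and preserves the isomorphism class of each flat bundle. So homothetic metrics have the same function $m_g$ and the same set $\mathcal N_g$. Below, $p_g$ and $z_g$ are the functions of Theorem \ref{theo:3} on the cover $\Sigma'$ under consideration.

\begin{proof}[Proof of Theorem \ref{theo:1}]
In constant curvature, \eqref{eq:top} is \cite[Corollary C]{FS23}. Suppose now that the curvature of $g$ is not constant. By Theorem \ref{theo:4}, two distinct numbers occur as symplectic eigenvalues of finite covers. Both occur on a common cover $\Sigma_0$. Let $\Sigma'$ be any finite normal cover of $\Sigma$ which covers $\Sigma_0$. Then $Q_g$ and $Q_g^\vee$ are not proportional on $\Sigma'$.

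Apply Lemma \ref{lem:cones} to $(z_g,p_g)$ and to $(p_g,z_g)$. By \eqref{eq:order}, this gives irreducible representations $\rho_\pm$, arbitrarily close to $\rho(0)$, with $m_g(\rho_\pm)=-\chi\dim\rho_\pm\pm1$. This proves (1).

For (2), suppose that $m_{g'}=m_g$ on irreducible representations. If $Q_{g'}$ were not proportional to $Q_g$ on $\Sigma'$, then Lemma \ref{lem:cones} would give a small free class $\theta$ with $p_g(\theta)=0$, $z_g(\theta)\neq0$ and $p_{g'}(\theta)\neq0$. By \eqref{eq:order}, we would have
\[
m_g(\rho(\theta))=-\chi(\Sigma')-1<m_{g'}(\rho(\theta)),
\]
a contradiction. So the two forms are proportional on every such $\Sigma'$, and Proposition \ref{prop:torelli} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:2}]
Suppose that $\mathcal N_g=\mathcal N_{g'}$, and let $\Sigma'$ be a finite normal cover. If $Q^\vee_g$ and $Q^\vee_{g'}$ were not proportional on $\Sigma'$, then Lemma \ref{lem:cones} would give a small free class $\theta$ with $z_g(\theta)=0$ and $z_{g'}(\theta)\neq0$. By \eqref{eq:factor}, $\rho(\theta)$ would lie in $\mathcal N_g\setminus\mathcal N_{g'}$.

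So the dual forms are proportional. Since $Q^\vee=\Omega(J^{-1}\cdot,\cdot)$ and $Q=\Omega(\cdot,J\cdot)$, the forms $Q_g$ and $Q_{g'}$ are proportional as well. Proposition \ref{prop:torelli} shows that $g$ and $g'$ are homothetic.
\end{proof}

\end{document}
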